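\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\F{{\mathbf F}}
\def\P{{\mathbf P}}
\def\Oc{{\mathcal O}}
\def\L{{\mathcal L}}
\def\X{{\mathcal X}}
\def\h{\hat{h}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Aut{\mathrm{Aut}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{sect}[thm]{}
\newtheorem{rem}[thm]{Remark}

\title[Lehmer's problem in finite characteristic]
{Lehmer's problem for abelian varieties over fields of finite characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Lehmer's conjecture for all elliptic curves over function fields
of one variable of characteristic $p$, with a constant that depends only
on $p$. In every dimension we prove the David--Hindry conjecture, in its
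relative form over the maximal abelian extension, for separable points of
abelian varieties over global function fields that have a supersingular
place and no isotrivial factor. The bounds have no logarithmic loss, and
$p=2$ is allowed.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global field of characteristic $p$ with field of constants
$\F_q$. Let $k\supset\F_q$ be an algebraically closed field, $F=kK$ the
corresponding function field over $k$, and $\Omega$ an algebraic closure
of $F$. We write $K^{ab}\subset K_s\subset\bar K\subset\Omega$ for the
maximal abelian extension, the separable closure and the algebraic closure
of $K$.

Let $X$ be an abelian variety of dimension $g\ge1$ over $K$ and $\L$ a
symmetric ample line bundle on $X$. Let $\h$ be the N\'eron--Tate height
on $X(\Omega)$ attached to $\L$, where every place of $F/k$ is counted
with degree $1$. An {\sl isotrivial factor} of $X$ is a nonzero isogeny
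factor of $X_{\bar K}$ that can be defined over a finite field.

The Tate conjecture on homomorphisms, proven over $K$ by Zarhin and Mori,
shows that the Galois group acts with large image on points of height
zero. Here is one of its consequences.

\begin{thm}[Zarhin {\cite[Sect. 2]{Zarhin}}]
If $X$ is simple and not of CM type, then $X(K^{ab})$ has only finitely
many torsion points of order prime to $p$.
\end{thm}

Lehmer's problem asks how large the Galois orbit of a point of small
{\sl positive} height must be. The classical conjecture predicts that a
point $P$ of degree $D$ and positive height satisfies $\h(P)\ge c/D$, with
$c>0$ independent of $P$. Over number fields, David and Hindry \cite{DH}
conjectured the stronger bound $cD^{-1/g_0}$, where $g_0$ is the dimension
of the Zariski closure of $\Z P$. In the {\sl relative} form of the
problem, the degree is measured over a large extension such as $K^{ab}$
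(see \cite{AZ,Carrizosa}).

Over number fields these bounds are known up to logarithmic factors for
abelian varieties of CM type \cite{Laurent,DH,Carrizosa}. For non-torsion
points rational over $K^{ab}$ a positive lower bound is known for all
abelian varieties \cite{BS}. For elliptic curves with nonintegral
$j$-invariant, Hindry and Silverman \cite{HS} obtained the exponent $2$,
up to logarithms. The function field version of their theorem reads as
follows.

\begin{thm}[Silverman \cite{Silverman}]
\label{old}
Let $E$ be a non-isotrivial elliptic curve over $F$, and let $p>3$. There
is $c>0$ such that $\h(P)\ge c\,[F(P):F]^{-2}$ for all non-torsion
$P\in E(\Omega)$.
\end{thm}

\section{Main results}

We obtain the conjectured exponents under the following hypothesis, which
concerns a single place.

\begin{defn}
We say that $X$ {\sl has a liftable Frobenius} if, after a finite
separable extension of $K$, there is a place $v$ of good reduction such
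that some positive power of the Frobenius endomorphism of the reduction at
$v$ is induced by an endomorphism of $X$.
\end{defn}

\begin{rem}
\label{examples}
On a supersingular abelian variety over a finite field, a power of
Frobenius is multiplication by an integer. So the hypothesis holds whenever
$X$ has a place of potentially good supersingular reduction. In
particular, it holds for {\sl every} non-isotrivial elliptic curve and its
powers, because a nonconstant $j$-invariant takes a supersingular value
at some place. It also holds for the generic fiber of any one-parameter
family, in any dimension, that has a supersingular member.
\end{rem}

\begin{thm}
\label{classical}
Suppose that $X$ has a liftable Frobenius. There is $c=c(X,\L,K)>0$,
independent of $k$, such that every $P\in X(\Omega)$ with $\h(P)>0$
satisfies
$$\h(P)\ge\frac{c}{[F(P):F]}.$$
\end{thm}

Applied to a universal elliptic curve, this yields a uniform statement.

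\begin{cor}
\label{elliptic}
For each prime $p$ there is $c(p)>0$ with the following property. Let $L$
be the function field of a curve over an algebraically closed field of
characteristic $p$, and let $E$ be an elliptic curve over $L$. Let $\h_L$
be the N\'eron--Tate height attached to the divisor $(0)$, every place of
$L$ having degree $1$. Then every $P\in E(\bar L)$ with $\h_L(P)>0$
satisfies
$$\h_L(P)\ge\frac{c(p)}{[L(P):L]}.$$
\end{cor}

Thus the exponent $2$ of Theorem \ref{old} becomes $1$, and the constant
depends neither on $E$ nor on the genus of $L$.

For $P\in X(K_s)$, the {\sl obstruction index} $\omega(P)$ is the least
$d\ge1$ such that some nonzero section of $\L^d$ defined over $K^{ab}$
vanishes at $P$. Since $\dim H^0(X,\L^d)\ge d^g$, we have
$$\omega(P)\le 2\,[K^{ab}(P):K^{ab}]^{1/g}. \eqno(1)$$

\begin{thm}
\label{relative}
Suppose that $X$ has a liftable Frobenius and no isotrivial factor. There
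is $c=c(X,\L,K)>0$ such that
$$\h(P)\ge\frac{c}{\omega(P)}$$
for every $P\in X(K_s)$ such that $\Z P$ is Zariski dense in $X$.
\end{thm}

\begin{cor}
\label{DHcor}
Let $X$ be as in Theorem \ref{relative}. There is $c=c(X,\L,K)>0$ such that
every non-torsion $P\in X(K_s)$ satisfies
$$\h(P)\ge c\,[K^{ab}(P):K^{ab}]^{-1/g_0},$$
where $g_0$ is the dimension of the Zariski closure of $\Z P$.
\end{cor}

\begin{cor}
\label{regulator}
Let $E$ be a non-isotrivial elliptic curve over $K$ and $r\ge1$. There is
$c=c(E,K,r)>0$ such that all $\Z$-linearly independent
$P_1,\dots,P_r\in E(K_s)$ satisfy
$$\h(P_1)\cdots\h(P_r)\ge\frac{c}{[K^{ab}(P_1,\dots,P_r):K^{ab}]}.$$
\end{cor}

\begin{rem}
Fix a point $P_0\in X(K_s)$ that generates a dense subgroup. If $NP=P_0$
with $p\nmid N$, then $\h(P)=N^{-2}\h(P_0)$ and $P$ has degree
$O(N^{2g})$. Hence Corollaries \ref{elliptic} and \ref{DHcor} are sharp up
to the constant. If $X$ is ordinary and $p^iP=P_0$, then $P$ has degree
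$O(p^{i(g+1)})$ and height $p^{-2i}\h(P_0)$. Hence for $g\ge2$
separability cannot be dropped from Corollary \ref{DHcor}.
\end{rem}

\begin{rem}
Several ingredients of the proofs are borrowed. Frobenius congruences were
brought to Lehmer's problem by Dobrowolski \cite{Dob}. Supersingular
places serve as a substitute for complex multiplication in
\cite{Habegger,GM}. Our treatment of ramification in abelian extensions
follows \cite{AD,AZ,BS}. The use of two-sided bounds for Hilbert functions
in place of a zero estimate comes from Amoroso and Viada \cite{AV}.

The step that is special to characteristic $p$ is Lemma \ref{amplify}.
It rests on the familiar fact that multiplication by $p$ factors through
Frobenius. Multiplying by $p^j$ makes a congruence between two Galois
orbits $p^j$ times deeper, and changes heights only by the factor $p^{2j}$.
For a suitable fixed $j$, one place then outweighs all error terms.
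\end{rem}

In Section \ref{heights} we bound interpolation determinants and Hilbert
functions. In Section \ref{congr} we produce congruences between Galois
orbits and show that deeply congruent orbits of small height satisfy the
same equations of low degree. The main results are proven in Section
\ref{proofs}. Section \ref{conclude} describes what remains open.

\section{Heights and Hilbert functions}
\label{heights}

\begin{sect}
\label{setup}
From now on $X$ has a liftable Frobenius. In Theorems \ref{classical} and
\ref{relative} and Corollary \ref{DHcor} we may replace $K$ by a finite
separable extension and $\L$ by a power. This multiplies $\h$ by a
constant and increases neither the degrees nor $\omega(P)$. So we assume
the following.
\begin{itemize}
\item[(a)] All endomorphisms of $X$ are defined over $K$, and
$\Aut(\Omega/K)$ fixes the points of $X(\Omega)$ killed by $p^2$.
\item[(b)] There are a place $v$ of good reduction, whose residue field is
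the field of constants $\F_q$, and $\alpha\in\End(X)$ that reduces at $v$
to the $q$-Frobenius endomorphism.
\item[(c)] $\L$ defines a projectively normal embedding $X\subset\P^n$,
and $\alpha^*\L\cong\L^q$.
\end{itemize}
For (b), extend the field of constants. For the last part of (c), note
that $\alpha^*\L\otimes\L^{-q}$ is trivial on the reduction. It is
therefore algebraically trivial; being symmetric, it has trivial square.

Thus $\deg(\alpha)=q^g$ and $\h(\alpha x)=q\h(x)$. Also $\alpha$ is central
in $\End(X)$, since reduction of endomorphisms is injective. The height
$\h$ is invariant under $\Aut(\Omega/K)$.

The place $v$ extends uniquely to a place of $F/k$. Let $\varpi\in K$ be a
uniformizer at $v$, and let $\X$ be the abelian scheme over the local ring
$\Oc_v\subset K$ with generic fiber $X$. We rigidify $\L$ at the origin and
extend it to a rigidified line bundle on $\X$. When an extension $w$ of $v$
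to $\Omega$ is given, we normalize it by $w(\varpi)=1$ and write $\Oc$ for
its valuation ring. Then $X(\Omega)=\X(\Oc)$. For $\delta\in\Q$, the
symbol $\varpi^\delta$ stands for any element of valuation $\delta$.
\end{sect}

\begin{sect}
We recall the canonical metrics (see \cite[Ch. III]{MB},
\cite[Sect. 9.5]{BG}). For a finite extension $F'/F$, normalize each place
$w$ of $F'$ so that it extends a normalized valuation of $F$. Put
$n_w=e_w/[F':F]$, where $e_w$ is the ramification index. Then
$\sum_{w\mid v}n_w=1$.

For $x\in X(F')$ and a nonzero vector $\xi$ in the fiber $\L^d(x)$, let
$w(\xi)=-\log\|\xi\|_w$ be given by the canonical metric. We have
$$\sum_w n_w\,w(\xi)=d\,\h(x). \eqno(2)$$
For a nonzero section $f$ of $\L^d$ over $F'$, let $w(f)$ be the infimum
of $w(f(x))$ over the points $x$ with values in an algebraic closure of
$F'_w$. Put $h(f)=-\sum_wn_w\,w(f)$. At places over $v$ the canonical
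metric is the one given by the model $(\X,\L)$. So there
$\varpi^{-w(f)}f$ is a section over $\X_{\Oc}$.

For $S\subset X(\Omega)$, let $I_d(S)\subset H^0(X_\Omega,\L^d)$ be the
space of sections that vanish on $S$, and let $H(S,d)$ be its codimension.
By \ref{setup}(c), this is the Hilbert function of $S$ in $\P^n$.
\end{sect}

\begin{lem}
\label{liouville}
There is $c_0=c_0(X,\L,K)\ge0$ with the following property. Let
$T\subset X(\Omega)$ be a nonempty finite set of points of height at most
$h$. Let $e=N^2$ with $p\nmid N$, let $H=H(T,e)$, and let $0\le m\le H$ and
$G\ge1$ be integers. Suppose that for every $w\mid v$ the image of
$$H^0(\X_{\Oc},\L^e)\to\bigoplus_{x\in T}x^*\L^e\cong\Oc^T$$
lies in $\Lambda+\varpi^G\Oc^T$ for some submodule $\Lambda\subset\Oc^T$
generated by $H-m$ elements. Then
$$Gm\le H(c_0+eh).$$
\end{lem}

\begin{proof}
Fix a basis of $H^0(X,\L)$ over $K$, and $c_0\ge0$ with $h(s)\le c_0$ for
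each of its elements $s$. The canonical metrics differ from those of a
fixed model by bounded amounts at finitely many places, so $c_0$ can be
chosen independently of $k$.

We claim that $H^0(X_\Omega,\L^e)$ is spanned by sections $f$ with
$h(f)\le c_0$. Since $p\nmid N$, the sheaf $[N]_*\Oc_X$ is the direct sum
of the $N$-torsion line bundles $\eta$ on $X_\Omega$. Each
$\L\otimes\eta$ is the translate of $\L$ by a torsion point $a$. Hence
$H^0(X_\Omega,\L^e)$ is spanned by the sections $u^*s$, where
$u(x)=Nx+a$ and $u^*\L$ is identified with $\L^e$. Under this
identification the pullback of the canonical metric differs from the
canonical metric by a constant $\kappa_w$ at each place. Applying (2) at
$x=0$ and using $\h(a)=0$, we get $\sum n_w\kappa_w=0$. Since $u$ is
surjective, $h(u^*s)=h(s)$. This proves the claim.

Choose such sections $f_1,\dots,f_H$ and points $x_1,\dots,x_H\in T$ with
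$\Delta=\det(f_i(x_j))\ne0$. Then $w(\Delta)\ge\sum_iw(f_i)$ at every
place. Let $w\mid v$. After division by $\varpi^{w(f_i)}$, each row is the
sum of a vector coming from $\Lambda$ and a vector divisible by
$\varpi^G$. Expand the determinant multilinearly. The terms with more than
$H-m$ rows from $\Lambda$ vanish, so $w(\Delta)\ge\sum_iw(f_i)+Gm$. By (2),
$$Heh\ge\sum_wn_w\,w(\Delta)\ge-Hc_0+Gm.$$
\end{proof}

The bounds in part (ii) of the next lemma are due to Chardin
\cite{Chardin} and Chardin--Philippon \cite{CP}. We include proofs that
work in any characteristic.

\begin{lem}
\label{hilbert}
\begin{itemize}
\item[(i)] Let $S\subset\P^n(\Omega)$ be finite. Then $H(S,d)$ is
nondecreasing in $d$ and equals $\#S$ for $d\ge\#S-1$. Moreover,
$H(S,\lambda d)\le\lambda^nH(S,d)$ for all integers $\lambda\ge1$.
\item[(ii)] Let $Z\subset\P^n_\Omega$ be the zero set of a family of forms
of degree $d$, and let $V$ be a union of irreducible components of $Z$,
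all of dimension $r$. For $\nu\ge nd$,
$$\binom{\nu-nd+r}{r}\deg V\le H(V,\nu)\le\binom{\nu+r}{r}\deg V.$$
\end{itemize}
\end{lem}

\begin{proof}
(i) Only the last assertion needs proof. Choose an affine chart that
contains $S$ and a monomial order compatible with the degree. Then $H(S,d)$
is the number of standard monomials of degree at most $d$. Divisors of
standard monomials are standard. The map
$(a_i)\mapsto(\lfloor a_i/\lambda\rfloor)$ on exponents has fibers of size
at most $\lambda^n$, and the assertion follows.

(ii) For the upper bound we may assume that $V$ is irreducible. Take a
finite, generically \'etale linear projection $V\to\P^r$ and a general
$y\in\P^r$. Suppose that a form of degree $\nu$ vanishes on $V$ to order
greater than $\nu$ at each of the $\deg V$ points over $y$. Its norm is a
form of degree $\nu\deg V$ that vanishes to a greater order at $y$. So the
form is zero on $V$. Counting conditions gives the bound.

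For the lower bound, first let $r=0$. Choose $n$ linear combinations of
the given forms such that the points of $V$ are isolated in their zero
scheme. Let $C_\bullet$ be their Koszul complex of sheaves on $\P^n$,
twisted by $\Oc_{\P^n}(\nu)$. Since $\nu\ge nd$, we have $H^i(C_i)=0$ for
$i\ge1$. Hence the forms of degree $\nu$ surject onto the hypercohomology
${\mathbf H}^0(C_\bullet)$. In the derived category, $C_\bullet$ splits
according to the connected components of the zero scheme. The summand at a
point of $V$ is the local ring of that scheme. So $H(V,\nu)=\deg V$.

If $r>0$, take a general hyperplane $\Pi$. Then $V\cap\Pi$ is a union of
components of $Z\cap\Pi$, it has degree $\deg V$, and
$H(V,\nu)\ge H(V,\nu-1)+H(V\cap\Pi,\nu)$. Sum over the degrees from $nd$ to
$\nu$ and use induction on $r$.
\end{proof}

\section{Congruences between Galois orbits}
\label{congr}

\begin{sect}
Fix $w\mid v$. Let $S$ be a finite family of points of $\X(\Oc)$, with
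repetitions allowed. Choose an affine open $U\subset\X$ through which they
all factor. Let $R(S)\subset\Oc^S$ be the image of the coordinate ring
$\Oc[U]$ of $U_{\Oc}$ under evaluation. It is integral and of finite type
over $\Oc$, hence a finite free $\Oc$-module. It is the coordinate ring of
the schematic closure of the points in $\X_{\Oc}$, so it does not depend
on $U$. In particular, we may choose $U$ so that $\L$ is trivial on it.

We say that $T$ is {\sl $\delta$-close} to $S$ if, for every $w\mid v$,
each element of $R(S\sqcup T)$ that vanishes on $S$ has valuation at least
$\delta$ at each point of $T$. This relation is not symmetric in general.
\end{sect}

\begin{lem}
\label{amplify}
\begin{itemize}
\item[(i)] Every element of $R(pS)$ is the $p$th power of an element of
$R(S)$.
\item[(ii)] Every element of $R(\alpha S)$ is congruent modulo
$\varpi\Oc^S$ to the $q$th power of an element of $R(S)$.
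\item[(iii)] If $T$ is $\delta$-close to $S$, then $pT$ is
$p\delta$-close to $pS$.
\end{itemize}
\end{lem}

\begin{proof}
Multiplication by $p$ factors through the relative Frobenius of $\X$. So
for $f\in\Oc[U]$ we have $f\circ[p]=\sum c_if_i^p$ with $c_i\in\Oc$ and
$f_i\in\Oc_v[[p]^{-1}U]$. This equals $(\sum c_i^{1/p}f_i)^p$, which
proves (i).

For (ii), let $U$ contain both $S$ and $\alpha S$. Write $f=\sum c_if_i$
with $c_i\in\Oc$ and $f_i\in\Oc_v[U]$. For $x\in S$ we have
$f_i(\alpha x)\equiv f_i(x)^q\bmod\varpi$ by \ref{setup}(b). Hence
$f(\alpha x)\equiv(\sum c_i^{1/q}f_i(x))^q\bmod\varpi$.

Part (iii) is (i) applied to $S\sqcup T$.
\end{proof}

In the next lemma $\sigma$ and $\tau$ are elements of $\Aut(\Omega/K)$.

\begin{lem}
\label{close}
Let $M$ be one of the fields below. Let $P\in X(\Omega)$ be separable
algebraic over $M$, and let $\Sigma$ be its orbit under $\Aut(\Omega/M)$.
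\begin{itemize}
\item[(i)] Let $M=F^{1/q^a}$ with $a\ge0$. Let $\sigma$ act on $k$ as the
$q$th power map, and put $\delta=q^{-a}$. Then $\alpha\Sigma$ is
$\delta$-close to $\sigma\Sigma$, and $\sigma\Sigma$ is
$\delta/q$-close to $\alpha\Sigma$.
\item[(ii)] Let $k=\bar{\F}_p$. Let $M/K$ be finite abelian and unramified
at $v$, and let $\sigma$ induce on $M$ the Frobenius element at $v$. Then
the conclusion of {\rm(i)} holds with $\delta=1$.
\item[(iii)] Let $k=\bar{\F}_p$, and let $M/K$ be finite abelian and
ramified at $v$. There is $\tau$, nontrivial on $M$, such that $\Sigma$
and $\tau\Sigma$ are $1/q$-close to each other.
\end{itemize}
\end{lem}

\begin{proof}
Fix $w\mid v$, put $\Oc_M=\Oc\cap M$, and choose $U$ containing all the
points involved. The ideal of $\Sigma$ in $\Oc[U]$ is generated by the
kernel $J$ of the evaluation map $\Oc_M[U]\to M(P)$. Indeed, $\Oc$ is flat
over $\Oc_M$, so $\Oc[U]/J\Oc[U]$ embeds in $M(P)\otimes_M\Omega$, which is
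$\Omega^\Sigma$ by separability. The same applies to the orbits
$\sigma\Sigma$, $\tau\Sigma$ and $\alpha\Sigma$. So it suffices to test
closeness on functions in $\Oc_M[U]$.

In cases (i) and (ii), $\sigma$ preserves $\Oc_M$, and
$\sigma(c)\equiv c^q\bmod\varpi^\delta$ for $c\in\Oc_M$. The set
$\sigma\Sigma$ depends only on $\sigma|_M$, so we may assume that $\sigma$
preserves $w$. Let $f\in\Oc_M[U]$, and let $f^\sigma$ be obtained by
applying $\sigma$ to the coefficients. By \ref{setup}(b),
$$f^\sigma(\alpha x)\equiv f(x)^q\bmod\varpi^\delta\qquad(x\in\Sigma).$$
If $f^\sigma$ vanishes on $\sigma\Sigma$, then $f(x)=0$, so
$w(f^\sigma(\alpha x))\ge\delta$. If $f^\sigma$ vanishes on
$\alpha\Sigma$, then $w(f^\sigma(\sigma x))=w(f(x))\ge\delta/q$.

In case (iii), the ramification groups are the same at all places over
$v$, because $M/K$ is abelian. Let $e$ be the ramification index and $G_i$
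the last nontrivial group in the lower numbering. Let $\tau$ induce a
nontrivial element of $G_i$. Then $w(\tau c-c)\ge(i+1)/e$ for $c\in\Oc_M$.

By the Hasse--Arf theorem and local class field theory
\cite[Ch. V, XV]{Serre}, the upper jumps are integers and $\#G_i\le q$. If
$i=0$, then $e\le q$. If $i>0$, then $i=\psi(t)$ for an integer $t\ge1$,
where $\psi$ is the Herbrand function, and
$i\ge\psi(t)-\psi(t-1)=e/\#G_i\ge e/q$. In both cases $(i+1)/e\ge1/q$. So
$f^\tau\equiv f\bmod\varpi^{1/q}$ for all $f\in\Oc_M[U]$. Since $f$
vanishes on $\Sigma$ exactly when $f^\tau$ vanishes on $\tau\Sigma$, the
assertion follows.
\end{proof}

We now fix positive integers $G$ and $j$, depending only on $(X,\L,K)$,
with
$$G\ge3\cdot12^n(c_0+1),\qquad p^j\ge qG. \eqno(3)$$
We also note that for every integer $d\ge1$ there is $N$ prime to $p$ with
$2d\le N^2\le12d$: take $\lceil\sqrt{2d}\,\rceil$ or its successor.

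\begin{prop}
\label{key}
Let $M$ be one of the fields in Lemma \ref{close}. Let $S$ and $T$ be
finite $\Aut(\Omega/M)$-orbits in $X(\Omega)$ that are $G$-close to each
other and consist of points of height at most $h$. Then
$$I_d(S)=I_d(T)\qquad\text{for all } d\ge1 \text{ with } 12dh\le1.$$
\end{prop}

\begin{proof}
Choose $e=N^2$ prime to $p$ with $2d\le e\le12d$. Put $H=H(S\cup T,e)$ and
$m=H-H(S,e)$. For $w\mid v$, the image of $H^0(\X_{\Oc},\L^e)$ in $\Oc^S$ is
free of rank $H-m$. An integral section that vanishes on $S$ has all its
values on $T$ divisible by $\varpi^G$. So Lemma \ref{liouville} applies to
$S\cup T$ and gives $m\le\epsilon H$, where $\epsilon=12^{-n}/3$.
Exchanging $S$ and $T$, we also get $H(T,e)\ge(1-\epsilon)H$.

Suppose that $I_d(S)\not\subset I_d(T)$. The group $\Aut(\Omega/M)$
preserves $I_d(S)$ and is transitive on $T$. Hence a general
$f\in I_d(S)$ vanishes at no point of $T$. The products of $f$ with
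sections of $\L^{e-d}$ vanish on $S$. By Lemma \ref{hilbert}(i),
$$m\ge H(T,e-d)\ge H(T,d)\ge12^{-n}H(T,e)\ge3\epsilon(1-\epsilon)H>\epsilon H.$$
This is a contradiction. The other inclusion follows by symmetry.
\end{proof}

\section{Proof of main results}
\label{proofs}

\begin{proof}[Proof of Theorem \ref{classical}]
Put $D=[F(P):F]$. Let $\Sigma$ be the orbit of $P$ under $\Aut(\Omega/F)$
and $s=\#\Sigma$. Then $D=sp^b$ and $F(P)=L^{1/p^b}$, where $L/F$ is
separable of degree $s$. Let $\sigma\in\Aut(\Omega/K)$ act on $k$ as the
$q$th power map.

{\sl Step 1. Suppose that $b=0$.} By Lemma \ref{close}(i), Lemma
\ref{amplify}(iii) and (3), the orbits $S=p^j\sigma\Sigma$ and
$T=p^j\alpha\Sigma$ are $G$-close to each other. Their points have the
distinct heights $p^{2j}\h(P)$ and $qp^{2j}\h(P)$, so the orbits are
disjoint. By Lemma \ref{hilbert}(i), $I_{2D}(S)\ne I_{2D}(T)$. Proposition
\ref{key} gives $24qp^{2j}D\,\h(P)>1$.

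{\sl Step 2. Suppose that no two distinct points of $\Sigma$ differ by a
point of $p$-power order.} Choose $a\ge0$ with $p^b\le q^a<qp^b$. Then $P$
is separable over $F^{1/q^a}$. Say that a family $S$ of $2s$ points
{\sl has depth $\delta$} if, for every $w\mid v$,
$$R(S)\subset\Lambda+\varpi^\delta\Oc^{2s}$$
with $\Lambda\subset\Oc^{2s}$ generated by $s$ vectors. By Lemma
\ref{close}(i), the family $S=\sigma\Sigma\sqcup\alpha\Sigma$ has depth
$q^{-a}$.

Raising coordinates to the $p$th power is additive. So Lemma \ref{amplify}
shows that $\alpha$ turns depth $\delta$ into depth $\min(q\delta,1)$, and
multiplication by $p$ turns it into depth $p\delta$. Hence
$T=p^j\alpha^aS$ has depth $p^j\ge G$.

The kernel of $p^j\alpha^{a+1}$ is killed by a power of $p$, and the two
halves of $T$ have different heights. So $T$ consists of $2s$ distinct
points. Choose $e=N^2$ prime to $p$ with $2s\le e\le12s$. Then
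$H(T,e)=2s$, and Lemma \ref{liouville} with $m=s$ gives
$$G/2\le c_0+12s\,p^{2j}q^{a+1}\h(P).$$
By (3), $12q^2p^{2j}D\,\h(P)\ge1$.

{\sl Step 3.} We prove that $D\,\h(P)\ge(12q^2p^{2j})^{-1}$ by induction on
$D$. By Steps 1 and 2, we may assume that $b>0$ and that
$\gamma P-P=t$ has order $p^i>1$ for some $\gamma\in\Aut(\Omega/F)$.

By \ref{setup}(a), $\gamma$ is congruent to $1$ modulo $p^2$ as an
automorphism of the divisible group $X(\Omega)[p^\infty]$. Hence
$1+\gamma+\dots+\gamma^{p-1}$ is $p$ times an automorphism of this group,
and $\gamma^pP-P$ has order $p^{i-1}$. So we may assume that $t$ has order
$p$. Then $\gamma t=t$, and $\Sigma$ contains $P+\Z t$. Therefore the
orbit of $pP$ has at most $s/p$ elements.

Since multiplication by $p$ factors through the relative Frobenius, $pP$
is rational over $L^{1/p^{b-1}}$. Thus $[F(pP):F]\le D/p^2$. As
$\h(pP)=p^2\h(P)$, the inductive hypothesis for $pP$ finishes the proof.
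\end{proof}

\begin{proof}[Proof of Corollary \ref{elliptic}]
Replacing $L$ by $L(P)$ multiplies the height by $[L(P):L]$, so we may
assume that $P\in E(L)$. Let $k$ be the field of constants of $L$. Put
$l=3$ if $p\ne3$ and $l=4$ if $p=3$. The field $L'=L(E[l])$ has degree at
most $48$ over $L$. So it suffices to bound $\h_{L'}(P)$ from below.

Over $L'$, the curve $E$ is a pullback of the universal elliptic curve over
a component of the modular curve $Y(l)$. If the classifying map is
constant, then $E_{L'}$ is constant. In this case $\h_{L'}(P)$ is the
degree of a nonconstant map of curves, so it is at least $1$.

Otherwise, let $K$ be the function field of that component over
$\F_p(\mu_l)$ and $X$ the universal curve over $K$. Then $L'$ is a finite
extension of $F=kK$, and $P\in X(L')$. By Remark \ref{examples} and Theorem
\ref{classical},
$$\h_{L'}(P)=[L':F]\,\h(P)\ge[F(P):F]\,\h(P)\ge c,$$
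where $c$ depends only on $p$.
\end{proof}

We will use the following special case of a theorem of Pink and Roessler
\cite[Th. 3.1]{PR}.

\begin{thm}
\label{PRthm}
Suppose that $X$ has no isotrivial factor. Let $\beta$ be an isogeny from
$X_{\bar K}$ to itself, none of whose eigenvalues is a root of unity. Then
every irreducible closed subvariety $W\subset X_{\bar K}$ with
$\beta W=W$ is a translate of an abelian subvariety.
\end{thm}

\begin{proof}[Proof of Theorem \ref{relative}]
We take $k=\bar{\F}_p$, so that $\Omega=\bar K$. Fix an integer
$c_1>gp^{2j(g-1)}$ such that $X$ is cut out in $\P^n$ by forms of degree
$c_1$. Fix an integer $B\ge n$ such that, for $0\le r\le g$, $d\ge1$ and
$\nu\ge Bd$,
$$\frac{9}{10}\cdot\frac{\nu^r}{r!}\le\binom{\nu-nd+r}{r}
\le\binom{\nu+r}{r}\le\frac{11}{10}\cdot\frac{\nu^r}{r!}. \eqno(4)$$
Put
$$C=2qB,\qquad d_0=c_1\omega(P),\qquad d_1=C^{2g}d_0,\qquad h=qp^{2j}\h(P).$$
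It suffices to prove that $12d_1h>1$. Assume that $12d_1h\le1$.

{\sl Step 1. A first equation.} For a finite abelian extension $M/K$, let
$\Sigma_M$ be the orbit of $P$ under $\Aut(\Omega/M)$, and put
$S_M=p^j\Sigma_M$. Choose $M$ over which there is a nonzero section $f$ of
$\L^{\omega(P)}$ that vanishes at $P$. Write $\dim H^0(X,\L^\nu)=\chi\nu^g$.
All multiples of $f$ vanish on $\Sigma_M$, so for $\nu>\omega(P)$
$$H(\Sigma_M,\nu)\le\chi\bigl(\nu^g-(\nu-\omega(P))^g\bigr)
\le\chi g\,\omega(P)\nu^{g-1}.$$
Pulling sections back by $[p^j]$, we get
$H(S_M,d_0)\le H(\Sigma_M,p^{2j}d_0)<\chi d_0^g$. Thus
$I_{d_0}(S_M)\ne0$.

{\sl Step 2. Removing the ramification.} Suppose that $M/K$ is ramified at
$v$, and let $\tau$ be as in Lemma \ref{close}(iii). By Lemma
\ref{amplify}(iii) and (3), $S_M$ and $\tau S_M$ are $G$-close to each
other. By Proposition \ref{key}, the space $I_{d_0}(S_M)$ is
$\tau$-invariant. Let $M'\subsetneq M$ be the subfield fixed by $\tau$.
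Then $S_{M'}=\bigcup_i\tau^iS_M$, so
$I_{d_0}(S_{M'})=I_{d_0}(S_M)\ne0$. Repeating this step, we may assume that
$M/K$ is unramified at $v$.

Put $S=S_M$ and $\Gamma=\Aut(\Omega/M)$. Let $\sigma$ be as in Lemma
\ref{close}(ii), and let $\phi=\sigma^{-1}\alpha$ act on points and closed
subsets of $X_\Omega$. It preserves irreducibility and dimension, and it
sends $\Gamma$-orbits to $\Gamma$-orbits. As above, $\sigma S$ and
$\alpha S$ are $G$-close to each other. Proposition \ref{key} gives
$$I_d(\phi S)=I_d(S)\qquad(1\le d\le d_1). \eqno(5)$$

{\sl Step 3. Choosing a degree.} For $d_0\le d\le d_1$, let
$Z(d)\subsetneq X_\Omega$ be the zero set of $I_d(S)$. It is
$\Gamma$-stable, contains $S$ and $\phi S$, and is cut out in $\P^n$ by
forms of degree $d$. It shrinks as $d$ grows.

Let $r(d)$ and $r'(d)$ be the dimensions of $Z(d)$ at the points of $S$
and of $\phi S$ respectively. Both are nonincreasing in $d$ and lie
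between $0$ and $g-1$. So there is $d=C^id_0$ with $0\le i<2g$ such that
$$r:=r(d)=r(Cd),\qquad r':=r'(d)=r'(Cd).$$
Let $W$ be an $r$-dimensional component of $Z(Cd)$ through $p^jP$, and let
$V$ be the union of its $\Gamma$-conjugates. Define $V'\supset\phi S$, of
dimension $r'$, in the same way. Both $V$ and $V'$ are unions of
components of $Z(d)$.

Put $\nu=Bd$. By (5), for $\mu\in\{\nu,2\nu\}$ and any subset
$Y\subset Z(\mu)$ that contains $S$ or $\phi S$,
$$H(Y,\mu)=H(S,\mu). \eqno(6)$$
Apply this to $V$ and $V'$. By Lemma \ref{hilbert}(ii) and (4), the ratio
$H(S,2\nu)/H(S,\nu)$ is within a factor $11/9$ of both $2^r$ and $2^{r'}$.
Since $(11/9)^2<2$, we get $r=r'$.

{\sl Step 4. The set $V$ is invariant.} If $f\in I_\nu(S)=I_\nu(\phi S)$,
then $\alpha^*f^\sigma$ lies in $I_{q\nu}(S)$. Since $q\nu\le Cd$, this
section vanishes on $V$, so $f$ vanishes on $\phi V$. Thus
$$\phi S\subset\phi V\subset Z(\nu)\subset Z(d).$$
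Each component of $\phi V$ meets $\phi S$ and has dimension $r'$, so it is
a component of $Z(d)$.

Suppose that $\phi V\ne V$. The components of each of these sets form a
single $\Gamma$-orbit, so they have no component in common. By (6), the
sets $V$, $\phi V$ and $V\cup\phi V$ have the same Hilbert function at
$\nu$. Lemma \ref{hilbert}(ii) and (4) then give
$$9(\deg V+\deg\phi V)\le11\min(\deg V,\deg\phi V),$$
which is absurd. So $\phi V=V$, that is, $\alpha V=\sigma V$.

{\sl Step 5. Conclusion.} The set $V$ is defined over a finite extension of
$K$, so it is stable under a positive power of $\sigma$. Since $\alpha$
commutes with $\sigma$, a positive power of $\alpha$ permutes the
components of $V$. Hence $\beta W=W$ for some $\beta=\alpha^a$ with
$a\ge1$.

The eigenvalues of $\beta$ have absolute value $q^{a/2}$. By Theorem
\ref{PRthm}, $W=p^jP+Y$ for an abelian subvariety $Y\ne X$. Then
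$\beta Y=Y$ and $(\beta-1)p^jP\in Y$. Since $\beta-1$ induces an isogeny of
$X/Y$, the image of $P$ in $X/Y$ is torsion. This contradicts the density
of $\Z P$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{DHcor}]
Choose absolutely simple abelian subvarieties $X_1,\dots,X_t$ of $X$ such
that addition $\prod X_i\to X$ is an isogeny. For
$J\subset\{1,\dots,t\}$ put $X_J=X/\sum_{i\in J}X_i$. The central
endomorphism $\alpha$ descends to $X_J$. So Theorem \ref{relative} applies
to each of the finitely many nonzero $X_J$, equipped with fixed symmetric
ample line bundles.

Let $Y$ be the identity component of the Zariski closure of $\Z P$. By
complete reducibility, there is $J$ such that $Y\to X_J$ is an isogeny. The
image $Q$ of $P$ generates a dense subgroup of $X_J$, and $\dim X_J=g_0$.
The point $Q$ is rational over $K(P)$, and its height is at most a constant
times $\h(P)$. Now apply Theorem \ref{relative} and (1) to $Q$.
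\end{proof}

\begin{proof}[Proof of Corollary \ref{regulator}]
By Remark \ref{examples}, Corollary \ref{DHcor} applies to all powers of
$E$. In particular, $h=\min_i\h(P_i)$ is positive. Choose positive integers
$m_i$ prime to $p$ with $\h(P_i)/h\le m_i^2\le9\h(P_i)/h$, and points
$Q_i\in E(K_s)$ with $m_iQ_i=P_i$. Since $\End(E_{\bar K})=\Z$, the point
$Q=(Q_1,\dots,Q_r)$ generates a dense subgroup of $E^r$.

Put $D=[K^{ab}(P_1,\dots,P_r):K^{ab}]$. The height of $Q$ is at most $rh$,
and its degree over $K^{ab}$ is at most $D\prod m_i^2$. Hence
$$c^r\le(rh)^rD\prod_im_i^2\le(9r)^rD\prod_i\h(P_i),$$
where $c$ is the constant of Corollary \ref{DHcor} for $E^r$.
\end{proof}

\section{Concluding Remarks}
\label{conclude}

The bound of Theorem \ref{classical} also holds when $X$ is isogenous to a
product of abelian varieties, each of which has a liftable Frobenius,
possibly at different places. Indeed, it suffices to project $P$ to a
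factor on which its height is positive.

For elliptic curves, the results above need no hypothesis on the
reduction. In dimension $g\ge2$, a liftable Frobenius is a real
restriction: the supersingular locus has codimension greater than $1$ in
the moduli space, and a curve may miss it. We do not prove Lehmer's
conjecture for abelian varieties without such a lift. The argument also
does not apply over number fields, where Lemma \ref{amplify}(i) fails.

\end{document}
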